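# The Livšic problem for pairs of matrix cocycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Must two matrix cocycles over a hyperbolic system be cohomologous if they have equal periodic data? We show that the answer is yes for $C^\infty$ cocycles, with no bunching or spectral assumption. It is no for Hölder cocycles and in every finite regularity, already in $SL(2,\mathbb R)$. In finite regularity we prove cohomology under a distortion bound that is sharp for shifts and for automorphisms of $\mathbb T^2$, where it is exactly twice the fiber bunching bound. Measurable cohomology always holds, for every fully supported ergodic measure.

## 1. Introduction

Let $(X,f)$ be a transitive Anosov diffeomorphism of a closed connected manifold, a topologically mixing locally maximal hyperbolic set, or a mixing subshift of finite type with metric $d(x,y)=\nu^{\min\{|i|:\,x_i\ne y_i\}}$. We assume that $X$ is infinite. A map $A:X\to GL(m,\mathbb R)$ generates the cocycle
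$$A^n_x=A_{f^{n-1}x}\cdots A_x,\qquad A^{-n}_x=(A^n_{f^{-n}x})^{-1}.$$
Cocycles $A$ and $B$ are *cohomologous* if $A_x=C(fx)B_xC(x)^{-1}$ for some $C:X\to GL(m,\mathbb R)$. They have *equal periodic data* if $A^n_p=B^n_p$ whenever $f^np=p$. The Livšic problem asks whether equal periodic data imply continuous cohomology.

### Previous results

For Hölder cocycles the answer is known to be positive in the following cases.

* Abelian groups (Livšic [L]).
* Compact groups (Parry [Pa]) and cocycles of bounded distortion (Schmidt [Sch]). Kalinin and Sadovskaya [KS1] showed that boundedness and uniform quasiconformality can be read off from periodic data, even for Banach cocycles.
* The case $B\equiv I$ (Kalinin [K]).
* Fiber bunched cocycles (Backes [Ba], Sadovskaya [S1]), including Banach cocycles [S2].
* Cocycles whose periodic Lyapunov spectrum is nearly constant (Kalinin and Sadovskaya [KS2], 2026). These split into fiber bunched blocks.

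The general problem is recorded as open by Butler [Bu, Question (1)], who allows the periodic data to be conjugate by a continuous map. To my knowledge, no counterexample was known, and no theorem covered arbitrary pairs in any regularity.

### Results

We speak of the *smooth case* when $f$ is a $C^\infty$ Anosov diffeomorphism. Throughout, $r\in(0,1)$, except that in the smooth case any $r\in(0,\infty]\setminus\mathbb N$ is allowed. We write $C^r$ for the usual Hölder classes.

Fix $\chi_s,\chi_u>0$ such that, for $n\ge0$, the map $f^n$ has Lipschitz constant $O(e^{-\chi_sn})$ on local stable leaves and $f^{-n}$ has Lipschitz constant $O(e^{-\chi_un})$ on local unstable leaves. Put $\chi=\min(\chi_s,\chi_u)$. With $\varrho$ denoting spectral radius, define
$$\kappa(A,p)=\tfrac1n\log\big(\varrho(A^n_p)\,\varrho((A^n_p)^{-1})\big)\quad(f^np=p),\qquad \kappa(A)=\sup_p\kappa(A,p).$$
By Kalinin's theorem, recalled in §2, $\kappa(A)$ is the exponential growth rate of $\sup_x\|A^n_x\|\|(A_x^n)^{-1}\|$. In terms of these uniform rates, an $r$-Hölder cocycle is fiber bunched when $\kappa(A)<r\chi$. (The papers [S1, S2] also allow rates that depend on the point.)

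**Theorem A.** *In the smooth case, any two $C^\infty$ cocycles $A,B:X\to GL(m,\mathbb R)$ with equal periodic data are $C^\infty$ cohomologous.*

**Theorem B.** *Let $r<\infty$, and let $A,B:X\to GL(m,\mathbb R)$ be $C^r$ cocycles with equal periodic data. If*
$$\kappa(A)<r(\chi_s+\chi_u),\tag{1}$$
*then they are Hölder cohomologous. If $\kappa(A)<r\chi$, they are $C^r$ cohomologous.*

**Theorem C.** *Let $r<\infty$, and let $\Lambda>1$ be a Lipschitz constant for $f$ and $f^{-1}$. There are $C^r$ cocycles $A,B:X\to SL(2,\mathbb R)$ with equal periodic data and $\kappa(A)=2r\log\Lambda$ that are not continuously cohomologous.*

So the Hölder problem, and with it Butler's question, has a negative answer over every hyperbolic system. For a subshift, or a hyperbolic automorphism of $\mathbb T^2$ with a suitable flat metric, one can take $\chi_s=\chi_u=\log\Lambda$. The example then gives equality in (1), so **condition (1) is sharp** for these systems.

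**Theorem D.** *Any two Hölder cocycles $A,B:X\to GL(m,\mathbb R)$ with equal periodic data are measurably cohomologous with respect to every ergodic invariant probability measure of full support.*

The proofs give two supplements.

* In Theorems A and B, if $A$ and $B$ take values in a closed subgroup, then so does the conjugacy.
* In Theorems A, B and D, it suffices that $A^n_p=P(p)B^n_pP(p)^{-1}$ for the periodic points of one nonempty open set $O$, where $P:O\to GL(m,\mathbb R)$ is as regular as the cocycles. For Theorem B we then also require $A^n_p$ and $B^n_p$ to have the same eigenvalues at all periodic points.

In the smooth case, the second supplement is a necessary and sufficient condition for smooth cohomology.

The method also applies to periodic data with much less regular conjugacies. For smooth cocycles, fiber bunching is then needed on only one periodic orbit.

**Theorem E.** *In the smooth case, let $A,B$ be $C^\infty$ cocycles and let $q$ be a point of least period $N$. Then $A$ and $B$ are $C^\infty$ cohomologous under either of the following hypotheses.*

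*(a) They take values in $GL(\mathcal V)$ for a Banach space $\mathcal V$. For some $\alpha\in(0,1]$ we have $\kappa(A,q)<\alpha\chi$, and for all $p=f^np$ near $q$ we have $A^n_p=P(p)B^n_pP(p)^{-1}$ with $\|P(p)-P(q)\|=O(d(p,q)^\alpha)$.*

*(b) They take values in $SL(2,\mathbb R)$, $\operatorname{tr}A^n_p=\operatorname{tr}B^n_p$ whenever $f^np=p$, and $|\operatorname{tr}A^N_q|<2$. Here the conjugacy takes values in $GL(2,\mathbb R)$.*

Part (a) should be compared with [S2], which assumes fiber bunching everywhere. Trace theorems like (b) were known for unitary cocycles [CL] and for fiber bunched $SL^\pm(2,\mathbb R)$ cocycles [MP].

### Method

A conjugacy is an invariant section of the cocycle $Y\mapsto A_xYB_x^{-1}$. As in [Pa, Sch, Ba, S1], we construct it on the stable and unstable leaves of a periodic orbit and compare the two constructions at homoclinic points. Earlier proofs depend on holonomies, which need not exist here. Two tools replace them.

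The first is a bundle of centralizers of the periodic data (§5). On an open dense set it contains the whole discrepancy between $A$ and $B$, and the return maps act trivially on it. The second is an extension theorem (§3), which carries the resulting solution to all of $X$.

## 2. Preliminaries

The letter $c$ denotes constants that may change from line to line. Put $\gamma=\min(r,1)$, and let $\|\cdot\|_r$ be the $C^r$ norm. We use the following standard facts [KH].

**(H1)** There is $k_0$ such that $f^{-k}z\in W^u_{loc}(f^{-k}x)$ whenever $y\in W^u_{loc}(x)$, $z\in W^u_{loc}(y)$ and $k\ge k_0$. The analogue holds for stable leaves.

**(H2)** If $d(x,y)$ is small, then $W^u_{loc}(x)\cap W^s_{loc}(y)$ contains a point within $c\,d(x,y)$ of $x$ and $y$.

**(H3)** For small $\delta$, every periodic $\delta$-pseudo-orbit is $c\delta$-shadowed by a periodic orbit. If $\delta=d(x,f^nx)$, the shadowing point $p=f^np$ satisfies $d(f^ix,f^ip)\le c\delta e^{-\chi\min(i,n-i)}$ for $0\le i\le n$.

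**(H4)** The map $f$ is expansive and has periodic specification. Periodic points are dense, and so are the stable and unstable leaves of each of them.

In the smooth case, local leaves are parametrized by a fixed Euclidean ball. The parametrizations are uniformly bi-Lipschitz and uniformly bounded in each $C^j$. Norms on local leaves are computed in these coordinates, where
$$\|w\|_j\le c\,\|w\|_0^{1-j/r}\|w\|_r^{j/r}\qquad(j\in\mathbb N,\ j<r<\infty).\tag{2}$$

**Kalinin's theorem** [K, Theorem 1.3]. *Let $F$ be a Hölder matrix cocycle. Suppose that, whenever $f^np=p$ with $n\ge1$, the eigenvalues of $F^n_p$ have moduli in $[e^{-\kappa n},e^{\kappa n}]$. Then for every $\varepsilon>0$ we have $\|F^n_x\|\le c_\varepsilon e^{(\kappa+\varepsilon)|n|}$ for all $x\in X$ and $n\in\mathbb Z$.*

**Journé's theorem** [J]. *In the smooth case, for $r\notin\mathbb N$, a function that is uniformly $C^r$ along stable and unstable leaves is $C^r$.*

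Journé's theorem also holds for Banach-valued functions, because a weakly $C^r$ map is $C^r$ when $r\notin\mathbb N$.

## 3. An extension theorem

Let $E$ be a Banach space and $F:X\to GL(E)$ a cocycle. An $E$-valued function $u$ on an invariant set is an *invariant section* if $u(fx)=F_xu(x)$.

**Theorem 3.1.** *Let $r<\infty$, and let $F$ be $C^r$ with $\|F^n_x\|\le ce^{\kappa|n|}$ for all $x$ and all $n\in\mathbb Z$, where $\kappa<r(\chi_s+\chi_u)$. Let $\mathcal O$ be the orbit of a periodic point $q$. Let $u^s,u^u$ be invariant sections over $W^s(\mathcal O)$ and $W^u(\mathcal O)$ such that*

* *each is $C^r$ on a neighborhood of $q$ in the corresponding local leaf;*
* *$u^s=u^u$ on $W^s(\mathcal O)\cap W^u(\mathcal O)$.*

*Then they are restrictions of a Hölder invariant section $u$ on $X$. If $\kappa<r\chi$, then $u$ is $C^r$.*

**Proof.** Choose $\sigma<r$, $\sigma\ne0$, with
$$\kappa-r\chi_u<\sigma\chi_s,\qquad \kappa-r\chi_s<\sigma\chi_u.\tag{3}$$
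This is possible because both inequalities hold at $\sigma=r$. If $\kappa<r\chi$, choose $\sigma<0$. Put $\sigma_+=\max(\sigma,0)$ and $\eta=\gamma(1-\sigma_+/r)>0$.

*Step 0: a grid of mesh $e^{-t}$.* For real $a$ let
$$\Gamma^u_a=\{x: f^{-j}x\in W^u_{loc}(\mathcal O)\text{ for all integers }j\ge a\}.$$
Define $\Gamma^s_a$ in the same way using $f^j$ and $W^s_{loc}(\mathcal O)$. The sets $\Gamma^u_a$ increase to $W^u(\mathcal O)$, and $f^{-k}\Gamma^u_a=\Gamma^u_{a-k}$. By (H1),
$$x\in\Gamma^u_a,\ a\ge0\quad\Longrightarrow\quad W^u_{loc}(x)\subset\Gamma^u_{a+2k_0}.\tag{4}$$
The stable analogues hold too. Put $U_t=\Gamma^u_{t/\chi_s}$ and $S_t=\Gamma^s_{t/\chi_u}$. We claim:

**(G)** For all large $t$ and all $x\in X$, each of the sets $W^u_{loc}(x)\cap S_t$ and $W^s_{loc}(x)\cap U_t$ contains a point within $ce^{-t}$ of $x$.

Indeed, by density of $W^s(\mathcal O)$, (H2) and (4), some $\Gamma^s_b$ meets every local unstable leaf. Let $j=\lfloor t/\chi_u-b\rfloor$ and take $y\in W^u_{loc}(f^jx)\cap\Gamma^s_b$. Then $f^{-j}y$ lies in $W^u_{loc}(x)\cap S_t$, within $ce^{-\chi_uj}\le ce^{-t}$ of $x$. The other assertion is symmetric.

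For $t\ge0$ define
$$\mathcal M^u(t)=\sup_{U_t}|u^u|,\qquad \mathcal N^u(t)=\sup_{x\in U_t}\|u^u\|_{C^r(W^u_{loc}(x))}.$$
Define $\mathcal M^s,\mathcal N^s$ using $S_t$, and let $\mathcal M=\max(\mathcal M^u,\mathcal M^s)$. These functions are nondecreasing. They are finite by invariance, since boundedly many iterates carry each of the leaves involved into the given neighborhoods of $q$.

*Step 1: $\mathcal N^u(t),\mathcal N^s(t)\le ce^{\sigma_+t}$.* Let $k\ge2k_0$. For a function $w$ on $W^u_{loc}(f^{-k}x)$, put $\tilde w(y)=F^k_{f^{-k}y}w(f^{-k}y)$ on $W^u_{loc}(x)$. We have an inequality of Doeblin–Fortet (Lasota–Yorke) type,
$$\|\tilde w\|_r\le c_0e^{(\kappa-r\chi_u)k}\|w\|_r+c_k\|w\|_0,\tag{5}$$
where $c_0$ is independent of $k$ and both constants are independent of $x$.

For $r<1$, (5) is the product rule for Hölder seminorms. For $r>1$, write $\tilde w=\Phi\cdot(w\circ\psi)$ in coordinates, so that $\|\Phi\|_0\le ce^{\kappa k}$ and $\|D\psi\|_0\le ce^{-\chi_uk}$. Let $j=\lfloor r\rfloor$. The only term of $D^j\tilde w$ involving $D^jw$ is $\Phi\cdot(D^jw\circ\psi)(D\psi)^{\otimes j}$. Hence
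$$\|\tilde w\|_r\le c\|\Phi\|_0\|D\psi\|_0^{\,r}\|w\|_r+c_k\|w\|_j .$$
By (2), $\|w\|_j\le\varepsilon\|w\|_r+c_\varepsilon\|w\|_0$ for every $\varepsilon>0$. This proves (5).

By (3) we can fix $k$ with $c_0e^{(\kappa-r\chi_u)k}\le\frac12e^{\sigma\tau}$, where $\tau=k\chi_s$. Then (4), (5) and invariance give, for $t\ge\tau$,
$$\mathcal N^u(t)\le\tfrac12e^{\sigma\tau}\mathcal N^u(t-\tau)+c_k\mathcal M^u(t).$$
Now compare $x\in U_t$ with the point of $W^u_{loc}(x)\cap S_b$ given by (G). At that point $u^u=u^s$. So for all large $b$ and all $t\ge0$,
$$\mathcal M^u(t)\le\mathcal M^s(b)+ce^{-\gamma b}\mathcal N^u(t).$$
Fix $b$ with $c_k\,c\,e^{-\gamma b}\le\frac12$. Combining the two inequalities gives
$$\mathcal N^u(t)\le e^{\sigma\tau}\mathcal N^u(t-\tau)+2c_k\mathcal M^s(b).$$
Iterating yields $\mathcal N^u(t)\le ce^{\sigma_+t}$. The stable estimate follows in the same way from the second inequality in (3).

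*Step 2: $\mathcal M$ is bounded.* By invariance, $\mathcal M(t+1)\le c\mathcal M(t)$. By (4), for $x\in U_t$ we therefore have $|u^u|\le c\mathcal M(t)$ on $W^u_{loc}(x)$. Step 1, together with (2) when $r>1$, gives
$$|u^u(x)-u^u(y)|\le c\,(1+\mathcal M(t))\,e^{(\gamma-\eta)t}d(x,y)^\gamma\qquad(x\in U_t,\ y\in W^u_{loc}(x)).\tag{6}$$
The same holds for $u^s$.

Apply (6) to $x\in U_{t+1}$ and the point $y\in W^u_{loc}(x)\cap S_t$ given by (G). Do the same with stable and unstable interchanged. For large $t$ we obtain
$$1+\mathcal M(t+1)\le(1+ce^{-\eta t})(1+\mathcal M(t)).$$
Thus $\mathcal M$ is bounded.

*Step 3: chaining.* Fix $R>0$ and let $t$ be large. By (6), (H2) and the equality of $u^s$ and $u^u$ at intersection points,
$$x\in U_t,\ \ y\in S_t,\ \ d(x,y)\le Re^{-t}\quad\Longrightarrow\quad|u^u(x)-u^s(y)|\le c_Re^{-\eta t}.\tag{7}$$
Given $x\in X$, choose $x_n\in U_n$ and $y_n\in S_n$ within $ce^{-n}$ of $x$. Apply (7) to the pairs $(x_n,y_n)$ and $(x_{n+1},y_n)$. It follows that $u^u(x_n)$ and $u^s(y_n)$ converge to a common limit $u(x)$, with error at most $ce^{-\eta n}$.

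If $d(x,x')\le e^{-n}$, applying (7) to $(x_n,y'_n)$ gives $|u(x)-u(x')|\le ce^{-\eta n}$. So $u$ is $\eta$-Hölder. If $x\in W^u(\mathcal O)$, applying (7) to $(x,y_n)$ for large $n$ gives $u(x)=u^u(x)$. Likewise $u$ extends $u^s$. It is invariant by density.

*Step 4: regularity.* Suppose $\kappa<r\chi$, so that $\sigma_+=0$. If $r<1$, then $\eta=r$ and we are done. If $r>1$, Step 1 bounds the $C^r$ norm of $u$ uniformly on dense families of local stable and unstable leaves. These bounds pass to uniform limits, hence to all local leaves. Journé's theorem completes the proof. ∎

## 4. Solutions near a periodic point

A *local $C^r$ cocycle* on an open set $V\subset X$ is a family of locally $C^r$ maps $G^n:V\cap f^{-n}V\to GL(E)$, $n\in\mathbb Z$, such that $G^{k+n}_x=G^k_{f^nx}G^n_x$ whenever $x,f^nx,f^{k+n}x\in V$. The intermediate iterates need not lie in $V$.

**Lemma 4.1.** *Let $G$ be a local $C^r$ cocycle on $V$, and let $q\in V$ have least period $N$. Put $L=G^N_q$. Suppose that $\varrho(L^{\pm1})<e^{\alpha\chi N}$ for some $0<\alpha\le\gamma$, and that $Lw=w$.*

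*(i) On small neighborhoods $\Delta^s,\Delta^u$ of $q$ in its local leaves, the limits*
$$u^s(x)=\lim_{k\to\infty}(G^{kN}_x)^{-1}w,\qquad u^u(x)=\lim_{k\to\infty}(G^{-kN}_x)^{-1}w$$
*exist and are $C^r$.*

*(ii) Suppose that each periodic point $p$ near $q$ has a vector $w_p$ with $|w_p-w|\le c\,d(p,q)^\alpha$ and $G^n_pw_p=w_p$ whenever $f^np=p$. Then $G^n_xu^u(x)=u^s(f^nx)$ whenever $x\in\Delta^u$, $n\ge1$ and $f^nx\in\Delta^s$.*

**Proof.** It suffices to treat finite $r$. Put $g=f^N$ and $\theta=e^{-\alpha\chi N}$. Choose $\lambda>\max(1,\varrho(L),\varrho(L^{-1}))$ with $\lambda\theta<1$. In the equivalent norm $\sup_{k\in\mathbb Z}\lambda^{-|k|}|L^kv|$ we have $\|L^{\pm1}\|\le\lambda$. Take $\Delta^s,\Delta^u$ so small that all the sets $g^k\Delta^s$ and $g^{-k}\Delta^u$, $k\ge0$, lie well inside a neighborhood of $q$ on which $G^{\pm N}$ and their inverses have finite $C^r$ norm.

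(i) On $\Delta^s$ write $(G^N_{g^kx})^{-1}=L^{-1}+R_k(x)$. Then $\|R_k\|_r\le c\theta^k$. For $r<1$ this is immediate. For $r>1$ it follows from the chain rule, since each derivative of $g^k|_{\Delta^s}$ of positive order is $O(e^{-\chi Nk})$.

Thus $\Pi_k=(G^{kN})^{-1}$ satisfies $\|\Pi_{k+1}\|_r\le(\lambda+c\theta^k)\|\Pi_k\|_r$, so $\|\Pi_k\|_r\le c\lambda^k$. Consequently
$$\|\Pi_{k+1}w-\Pi_kw\|_r=\|\Pi_kR_kw\|_r\le c(\lambda\theta)^k ,$$
which is summable. The unstable case is symmetric.

(ii) We first record a perturbation estimate. Let $y\in\Delta^s$, let $k$ be large, and suppose that $d(g^iy',g^iy)\le ce^{-\chi Nk}$ for $0\le i\le k$. Then
$$\|(G^{kN}_{y'})^{\pm1}\|\le c\lambda^k,\qquad\|(G^{kN}_{y'})^{\pm1}-(G^{kN}_y)^{\pm1}\|\le ck(\lambda\theta)^k.\tag{8}$$
Indeed, the factor at time $i$ in either product has norm at most $\lambda+c\theta^i$, and corresponding factors differ by at most $c\theta^k$. The same estimate holds in negative time near $\Delta^u$.

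Now let $x\in\Delta^u$ and $y=f^nx\in\Delta^s$. Both ends of the orbit segment from $g^{-k}x$ to $g^ky$ are within $ce^{-\chi Nk}$ of $q$. By (H3), the segment is $ce^{-\chi Nk}$-shadowed by the orbit of a point $p=f^{2kN+n}p$. Put $x'=g^kp$ and $y'=f^nx'$. The identity $G^{2kN+n}_pw_p=w_p$ reads
$$G^n_{x'}(G^{-kN}_{x'})^{-1}w_p=(G^{kN}_{y'})^{-1}w_p .$$
We have $|w_p-w|\le c\theta^k$. Letting $k\to\infty$ and using (8) gives the claim. ∎

**Remark 4.2.** Suppose the conclusions of (i) and (ii) hold for a cocycle $F$ defined on all of $X$. For $x\in W^s(\mathcal O)$ put $u^s(x)=\lim(F^n_x)^{-1}w$, where $n\to+\infty$ through the integers with $f^nx\in W^s(q)$. Define $u^u$ in the same way with $n\to-\infty$. These are invariant sections extending those in (i). Every orbit in $W^s(\mathcal O)\cap W^u(\mathcal O)$ visits $\Delta^u$ and later $\Delta^s$, so they agree there by (ii). They therefore satisfy both conditions on $u^s,u^u$ in Theorem 3.1.

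## 5. The centralizer bundle: proofs of Theorems A and B

We work under the weaker hypothesis of the second supplement. After shrinking $O$, a cutoff extends $P$ to a $C^r$ map $X\to GL(m,\mathbb R)$. Replacing $B_x$ by $P(fx)B_xP(x)^{-1}$, we may assume that
$$A^n_p=B^n_p\qquad\text{whenever }p\in O\text{ and }f^np=p.\tag{9}$$
Let $E=M_m(\mathbb R)$ and $F_xY=A_xYB_x^{-1}$.

**Proposition 5.1.** *There is an open dense set $\Omega_A\subset X$ with the following property. Each $q\in O\cap\Omega_A$ has a neighborhood $V$, with a $C^r$ family of injective linear maps $\Theta_x:\mathbb R^\ell\to E$ and a local $C^r$ cocycle $G$ on $V$ with fiber $\mathbb R^\ell$, such that*
$$\Theta_xe_1=I,\qquad F^n_x\Theta_x=\Theta_{f^nx}G^n_x,\qquad G^n_p=\mathrm{Id}\ \text{ whenever }f^np=p\in V.\tag{10}$$
*Moreover, for $n\ne0$ and $x,y\in V\cap f^{-n}V$,*
$$\|G^n_x\|\le e^{c|n|},\qquad\|G^n_x-G^n_y\|\le e^{c|n|}d(x,y)^\gamma.\tag{11}$$

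**Proof.** Let $\mathcal Z$ be the set of $C^r$ maps $D:X\to E$ such that $D(p)$ commutes with $A^n_p$ whenever $f^np=p$. This is a unital algebra under pointwise operations. So
$$Z_x=\{D(x):D\in\mathcal Z\}$$
is a unital subalgebra of $E$.

If $f^np=p$, then $A^n_{f^kp}=A^k_pA^n_p(A^k_p)^{-1}$. Hence for $D\in\mathcal Z$ and $k\in\mathbb Z$, the map $x\mapsto(A^k_x)^{-1}D(f^kx)A^k_x$ belongs to $\mathcal Z$. It follows that
$$A^k_xZ_x(A^k_x)^{-1}=Z_{f^kx}.\tag{12}$$
The function $\dim Z_x$ is lower semicontinuous and $f$-invariant. The set $\Omega_A$ on which it takes its maximum $\ell$ is therefore open, invariant and nonempty. By transitivity it is dense.

The key observation is that
$$R(x):=(B^k_x)^{-1}A^k_x\in Z_x\qquad\text{for every }x\in O\cap f^{-k}O.\tag{13}$$
To see this, let $p=f^np$ lie in $O\cap f^{-k}O$. Using (9) at $f^kp$ and at $p$,
$$A^k_pA^n_p(A^k_p)^{-1}=A^n_{f^kp}=B^n_{f^kp}=B^k_pA^n_p(B^k_p)^{-1}.$$
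So $R(p)$ commutes with $A^n_p$. Therefore $\rho R\in\mathcal Z$ for every $C^r$ cutoff function $\rho$ supported in $O\cap f^{-k}O$. This proves (13).

Now $F^k_xY=A^k_x\,(YR(x))\,(A^k_x)^{-1}$. By (12), (13) and equality of dimensions, $F^k_xZ_x=Z_{f^kx}$ whenever $x,f^kx\in O$. If $p=f^np\in O$, then $F^n_p$ is conjugation by $A^n_p$, which is the identity on $Z_p$.

Choose $D_1\equiv I,D_2,\dots,D_\ell\in\mathcal Z$ whose values at $q$ form a basis of $Z_q$. By maximality of $\ell$, their values form a basis of $Z_x$ for all $x$ near $q$. Take a small neighborhood $V\subset O$ of $q$ and put
$$\Theta_xe_i=D_i(x),\qquad\Theta_x^+=(\Theta_x^T\Theta_x)^{-1}\Theta_x^T,\qquad G^n_x=\Theta^+_{f^nx}F^n_x\Theta_x .$$
Then $G$ is a local cocycle satisfying (10). The bounds (11) follow from the last formula, since $\Theta$ and $\Theta^+$ are bounded and $\gamma$-Hölder on $V$ and $f^{\pm1}$ are Lipschitz. ∎

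**Proof of Theorems A and B.** Choose a periodic point $q\in O\cap\Omega_A\cap\Omega_B$, of least period $N$. Apply Lemma 4.1 to $G$, with $L=\mathrm{Id}$ and $w=w_p=e_1$. By (10),
$$(F^{\pm kN}_x)^{-1}I=\Theta_x(G^{\pm kN}_x)^{-1}e_1$$
on $\Delta^s$ and $\Delta^u$ respectively. So both conclusions of the lemma hold for $F$ with $w=I$. Remark 4.2 provides the sections $u^s$ and $u^u$.

In Theorem A, we have $\|F^n_x\|\le e^{\kappa|n|}$ for some finite $\kappa$. Theorem 3.1 therefore applies with every sufficiently large non-integer $r$.

In Theorem B, the eigenvalues of $F^n_p$ are ratios of eigenvalues of $A^n_p$. By Kalinin's theorem, Theorem 3.1 applies with any $\kappa$ slightly larger than $\kappa(A)$.

In both cases we obtain a map $C:X\to E$ of the asserted regularity such that $C(fx)B_x=A_xC(x)$ and
$$C(x)=\lim_{k\to\infty}(A^{kN}_x)^{-1}B^{kN}_x\qquad(x\in W^s(q)).\tag{14}$$
Interchanging $A$ and $B$ gives a continuous map $C'$ equal to $\lim(B^{kN}_x)^{-1}A^{kN}_x$ on $W^s(q)$. Thus $CC'=C'C=I$ on a dense set, hence everywhere, and $C$ is a conjugacy. Formula (14) also proves the supplement about closed subgroups. ∎

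## 6. The counterexample: proof of Theorem C

We use triangular cocycles whose diagonal exponent changes sign, as Pollicott and Walkden [PW] did for a different question. We plant singularities on two separate heteroclinic orbits. They impose incompatible conditions on any conjugacy.

In this section, "regular" means $C^\infty$ in the smooth case and Lipschitz otherwise. In the latter case $\|\cdot\|_1$ is the Lipschitz norm.

**The diagonal.** Put $Q=\Lambda^{2r}$. Choose four distinct periodic orbits $\mathcal O_1^\pm,\mathcal O_2^\pm$ and points $h_i\in W^u(\mathcal O_i^-)\cap W^s(\mathcal O_i^+)$ for $i=1,2$. The orbit closures $K_1,K_2$ of $h_1,h_2$ are disjoint. So are the compact sets
$$K^-=\overline{\{f^kh_i:k<0,\ i=1,2\}},\qquad K^+=\overline{\{f^kh_i:k\ge0,\ i=1,2\}}.$$
Take a small $\delta>0$, less than an expansivity constant. Choose regular functions $a:X\to[Q^{-1},Q]$ and $v:X\to[1,2]$ such that

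* $a=Q$ on the $\delta$-neighborhood of $K^-$, and $a=Q^{-1}$ on that of $K^+$;
* $v=i$ on the $\delta$-neighborhood of $K_i$.

**A singular solution of a regular equation.** Fix $i$ and write $h=h_i$. Choose uniformly regular functions $\rho_j:X\to[0,1]$, $j\in\mathbb Z$, supported in the $\delta$-ball about $f^jh$ and with $\rho_j(f^jh)=1$. For $n\ge1$ put
$$g_n=\prod_{|j|\le n}\rho_j\circ f^j,\qquad \xi_n=\sum_{|k|<n}Q^{-|k|}\,g_n\circ f^{-k}.$$
For $|k|\le n$, the function $g_n\circ f^{-k}$ is supported in the $\delta$-ball about $f^kh$. On that ball $a=Q^{|k|-|k+1|}$. The following difference therefore telescopes:
$$\phi_n:=\xi_n\circ f-a\,\xi_n=Q^{-(n-1)}g_n\circ f^n-Q^{-n}g_n\circ f^{-(n-1)}.\tag{15}$$

For integers $0\le l\le\lceil r\rceil$, the chain rule gives $\|\rho_j\circ f^k\|_l\le c\Lambda^{l|k|}$. Since $0\le\rho_j\le1$, the Leibniz rule then gives, for $|k|\le n$,
$$\|g_n\circ f^k\|_l\le c\Big(\sum_{|j|\le2n}\Lambda^{|j|}\Big)^l\le c\Lambda^{2nl}.$$
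Hence $\|\phi_n\|_l\le c\Lambda^{2n(l-r)}$.

It follows that $\phi^{(i)}=\sum_n\phi_n$ is $C^r$. Indeed, the series converges in $C^{\lfloor r\rfloor}$. With $\beta=r-\lfloor r\rfloor\in(0,1)$, the increment of its derivative of order $\lfloor r\rfloor$ over a distance $t$ is at most
$$c\sum_n\min\big(\Lambda^{-2n\beta},\ \Lambda^{2n(1-\beta)}t\big)\le ct^\beta .$$

The sequence $g_n$ is nonincreasing. By expansivity, for each $x\ne h$ we have $g_n(x)=0$ for all large $n$. So on each periodic orbit only finitely many $\xi_n$ are nonzero, and $\xi^{(i)}=\sum_n\xi_n$ is well defined on the set of periodic points. On that set,
$$\xi^{(i)}\circ f=a\,\xi^{(i)}+\phi^{(i)},\qquad v\,\xi^{(i)}=i\,\xi^{(i)},\qquad \xi^{(i)}(p)\to\infty\ \text{ as }p\to h_i .\tag{16}$$
The second identity holds because $\xi^{(i)}$ vanishes outside the $\delta$-neighborhood of $K_i$. The limit holds because $\xi_n\ge g_n\ge0$, each $g_n$ is continuous, and $g_n(h_i)=1$.

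**The cocycles.** Put $P=\operatorname{diag}(v,1)$ and
$$A=\begin{pmatrix}a&\phi^{(1)}+\phi^{(2)}\\0&1\end{pmatrix},\qquad \hat B=\begin{pmatrix}a&\phi^{(1)}+2\phi^{(2)}\\0&1\end{pmatrix},\qquad B_x=P(fx)^{-1}\hat B_xP(x).$$
These cocycles are $C^r$, and $\kappa(A)=\log Q=2r\log\Lambda$.

Let $f^np=p$, and put $\xi=\xi^{(1)}+\xi^{(2)}$ and $a^n_p=\prod_{0\le j<n}a(f^jp)$. By (16) we have $\xi^{(1)}+2\xi^{(2)}=v\xi$, and
$$A^n_p=\begin{pmatrix}a^n_p&(1-a^n_p)\xi(p)\\0&1\end{pmatrix},\qquad \hat B^n_p=\begin{pmatrix}a^n_p&(1-a^n_p)v(p)\xi(p)\\0&1\end{pmatrix}=P(p)A^n_pP(p)^{-1}.$$
Thus $A$ and $B$ have equal periodic data.

**There is no continuous conjugacy.** Since $B$ and $\hat B$ are continuously cohomologous, it suffices to show that every continuous matrix function $C=(C_{jk})$ with $C(fx)A_x=\hat B_xC(x)$ is singular.

The $(2,1)$ entry of this equation is $C_{21}=a\cdot C_{21}\circ f$. On the dense set $W^s(\mathcal O_1^+)$ we have $a^n_x\to0$, so $C_{21}\equiv0$. The diagonal entries then show that $C_{11}$ and $C_{22}$ are $f$-invariant. By transitivity they are constants, say $s$ and $t$. The $(1,2)$ entry becomes
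$$C_{12}\circ f-a\,C_{12}=(t-s)\phi^{(1)}+(2t-s)\phi^{(2)}.$$
On a periodic orbit with $a^n_p\ne1$ this equation has a unique solution. Hence at such points
$$C_{12}(p)=(t-s)\,\xi^{(1)}(p)+(2t-s)\,\xi^{(2)}(p).$$
These points are dense. Indeed, by specification, every open set contains periodic points whose orbits spend an arbitrarily long time near $\mathcal O_1^+$ and a bounded time elsewhere.

Let such points tend to $h_1$. Since $C_{12}$ is bounded and $\xi^{(2)}$ vanishes near $h_1$, (16) forces $t=s$. Letting them tend to $h_2$ forces $2t=s$. So $s=t=0$ and $C$ is singular.

Finally, divide $A$ and $B$ by the square roots of their determinants. This preserves $\kappa$ and equality of periodic data. It also preserves the absence of a continuous conjugacy, because $\det B/\det A=v/(v\circ f)$ is a coboundary. ∎

## 7. Measurable cohomology: proof of Theorem D

Take $r<1$, and let $\mu$ be ergodic with full support. Let $V,\Theta,G$ be given by Proposition 5.1. We show that $G$ is a coboundary on a set of positive measure. The argument adapts Kalinin's cone argument [K] and the nonuniform Livšic argument (see [KH, Supplement] and [BP]) to an induced cocycle that may be unbounded.

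**Inducing.** Fix a compact set $Y\subset V$ with $\mu(Y)>0$. Let $T=f^\tau$ be the first return map to $Y$, and put $H(x)=G^{\tau(x)}_x$. By Kac's lemma, $\tau$ is integrable. Hence $\tau(T^jx)=o(|j|)$ almost everywhere, and $\log\|H^{\pm1}\|$ is integrable by (11).

Let $\lambda_1>\dots>\lambda_k$ be the Lyapunov exponents of $H$ over $T$. For every $\varepsilon>0$, the Oseledets–Pesin reduction theorem [KH, Theorem S.2.10] gives a measurable map $\Xi:Y\to GL(\ell,\mathbb R)$ such that, almost everywhere,

* $\log\|\Xi(T^jx)^{\pm1}\|=o(|j|)$ as $j\to\pm\infty$;
* $\tilde H(x)=\Xi(Tx)H(x)\Xi(x)^{-1}$ is block diagonal, and its $i$-th block has singular values in $[e^{\lambda_i-\varepsilon},e^{\lambda_i+\varepsilon}]$.

Put $b=r\chi/2$. Take $4\varepsilon$ smaller than $b$, than all gaps between exponents, and than all nonzero $|\lambda_i|$. With $c$ as in (11), choose $K$ and a set $S\subset Y$ of positive measure such that
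$$\|\Xi(T^jx)^{\pm1}\|\le Ke^{b|j|/3},\qquad e^{c\tau(T^jx)}\le Ke^{b|j|/3}\qquad(x\in S,\ j\in\mathbb Z).$$
We may shrink $S$ to have arbitrarily small diameter without changing the constants below.

**Closing.** Suppose $x,T^nx\in S$ with $n\ge1$. Put $\delta=d(x,T^nx)$, let $t_j$ be the $j$-th return time of $x$ to $Y$, and write $j^*=\min(j,n-j)$. By (H3) there is $p=f^{t_n}p$ with $d(f^{t_j}p,T^jx)\le c\delta e^{-\chi j^*}$. In particular $f^{t_j}p\in V$. Define
$$M_j=\tilde H(T^jx),\qquad M'_j=\Xi(T^{j+1}x)\,G^{t_{j+1}-t_j}_{f^{t_j}p}\,\Xi(T^jx)^{-1}.$$
Using (10), (11), and the bounds defining $S$ at both $x$ and $T^nx$, we get
$$\|M'_j-M_j\|\le c\delta^re^{-bj^*},\qquad M'_{n-1}\cdots M'_0=\Xi(T^nx)\Xi(x)^{-1}.\tag{17}$$

**All exponents vanish.** Suppose $\lambda_1>0$. Write vectors as $(w_1,w')$, with $w_1$ in the first block. If $S$ has small diameter, every $M'_j$ preserves the cone $|w'|\le|w_1|$ and expands $|w_1|$ on it by a fixed factor greater than one. But the product in (17) has norm at most $K^2$, and by recurrence $n$ can be arbitrarily large. This is a contradiction.

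The same argument applied to the inverses excludes $\lambda_k<0$. Hence all exponents vanish, and $\|M_j^{\pm1}\|\le e^\varepsilon$.

**Returns to $S$ are close to the identity.** Put $\Pi_j=M_{j-1}\cdots M_0$, and define $\Pi'_j$ similarly. Then
$$\Pi_{j+1}^{-1}\Pi'_{j+1}=\big(I+\Pi_{j+1}^{-1}(M'_j-M_j)\Pi_j\big)\,\Pi_j^{-1}\Pi'_j .$$
For $j<h:=\lfloor n/2\rfloor$, the error term has norm at most $c\delta^re^{(2\varepsilon-b)j}$. Thus $\Pi'_h=\Pi_h(I+O(\delta^r))$. Working from the other end gives
$$M'_{n-1}\cdots M'_h=(I+O(\delta^r))M_{n-1}\cdots M_h.$$
Substituting into (17), we find
$$\Xi(T^nx)\Xi(x)^{-1}=(I+O(\delta^r))\,\Xi(T^nx)\,G^{t_n}_x\,\Xi(x)^{-1}\,(I+O(\delta^r)).$$
Since $\Xi^{\pm1}$ is bounded on $S$, it follows that
$$\|G^n_x-\mathrm{Id}\|\le c\,d(x,f^nx)^r\qquad\text{whenever }x,f^nx\in S.\tag{18}$$
Negative $n$ are covered by taking inverses.

**The conjugacy.** Put $S^{(n)}=S\cap f^{-n}S$. By ergodicity, we can choose $z\in S$ whose orbit meets every positive measure set of the form $S^{(n)}\cap W$, where $W$ ranges over a countable base of $X$. Define $\psi(f^jz)=G^j_z$ whenever $f^jz\in S$. By (18), $\psi$ is Hölder and uniformly close to the identity. So it extends continuously to the closure of its domain.

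Almost every $x\in S^{(n)}$ is a limit of points of the orbit of $z$ lying in $S^{(n)}$. By continuity, $\psi(f^nx)=G^n_x\psi(x)$ for such $x$.

Put $C(x)=\Theta_x\psi(x)e_1$ for almost every $x\in S$. This matrix is close to $\Theta_xe_1=I$, so it is invertible. It satisfies $C(f^nx)=A^n_xC(x)(B^n_x)^{-1}$ almost everywhere on $S^{(n)}$, for every $n$. The same formula therefore extends $C$ consistently to almost all of $\bigcup_nf^nS$, which has full measure. ∎

## 8. One periodic orbit: proof of Theorem E

Again let $F_xY=A_xYB_x^{-1}$. As in Theorem A, the growth condition in Theorem 3.1 holds for all large $r$.

**(a)** After conjugating $B$ by a constant, we may assume $P(q)=I$. Then $F^N_q$ is conjugation by $A^N_q$ on $E=L(\mathcal V)$. So it and its inverse have spectral radius at most $e^{N\kappa(A,q)}<e^{\alpha\chi N}$.

Apply Lemma 4.1 directly to $F$, with $w=I$ and $w_p=P(p)$. Remark 4.2 and Theorem 3.1 give a $C^\infty$ invariant section $C$ satisfying (14). Interchanging $A$ and $B$, with $w_p=P(p)^{-1}$, gives its inverse as in §5.

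**(b)** We use Parry's representation, following [CL]. The matrices $a=A^N_q$ and $b=B^N_q$ are elliptic, so their powers are bounded. Put $g=f^N$. For $y\in\Delta^s$ and $x\in\Delta^u$, the limits
$$H^s_A(y)=\lim_{k\to\infty}a^{-k}A^{kN}_y,\qquad H^u_A(x)=\lim_{k\to\infty}A^{kN}_{g^{-k}x}\,a^{-k}$$
exist in $SL(2,\mathbb R)$, because consecutive terms differ by a factor $I+O(e^{-\chi Nk})$.

Call $\omega=(x,n)$ a *loop* if $x\in\Delta^u$, $n\ge1$ and $f^nx\in\Delta^s$. Put
$$\pi_A(\omega)=H^s_A(f^nx)\,A^n_x\,H^u_A(x),$$
and define $\pi_B$ in the same way. These extend to representations of the free monoid generated by the loops.

Given loops $\omega_i=(x_i,n_i)$, $1\le i\le j$, concatenate the orbit segments from $g^{-k}x_i$ to $g^kf^{n_i}x_i$. By (H3), the resulting pseudo-orbit is $ce^{-\chi Nk}$-shadowed by a periodic orbit. Let $k\to\infty$ along a sequence for which $a^k\to I$ and $b^k\to I$. By (8), applied to $A$ and to $B$, the return matrices converge to $\pi_A(\omega_j)\cdots\pi_A(\omega_1)$ and $\pi_B(\omega_j)\cdots\pi_B(\omega_1)$. Hence $\pi_A$ and $\pi_B$ have the same character.

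The loop $(q,N)$ is sent to $a$ and $b$, so both representations are irreducible over $\mathbb R$. Irreducible representations with the same character in characteristic zero are isomorphic. So there is $w\in GL(2,\mathbb R)$ with $\pi_A(\omega)w=w\pi_B(\omega)$ for all $\omega$. In particular $F^N_qw=w$.

Lemma 4.1(i) now gives the smooth sections
$$u^s=(H^s_A)^{-1}wH^s_B,\qquad u^u=H^u_Aw(H^u_B)^{-1}.$$
For $\omega=(x,n)$, the relation $\pi_A(\omega)w=w\pi_B(\omega)$ says exactly that $F^n_xu^u(x)=u^s(f^nx)$. Remark 4.2 and Theorem 3.1 give a $C^\infty$ invariant section $C$ with $C(q)=w$. Its determinant is continuous and $f$-invariant, so it equals the nonzero constant $\det w$. Thus $C$ is a conjugacy. ∎

**Remaining questions.** Proposition 5.1 uses finite dimension, and I do not know whether Theorem A holds for all Banach cocycles. I also do not know whether smooth matrix cocycles with merely Hölder conjugate periodic data are always Hölder cohomologous when no periodic orbit is bunched.
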